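\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Lagrangian fibrations by Jacobians and the second fundamental form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the compactified relative Jacobian of a flat family of integral Gorenstein curves over $\PP^n$ is a Lagrangian fibration. We give a short proof that the curves form a complete linear system on a K3 surface, and that the discriminant locus has degree $6n+18$. This contains Sawon's theorem, and removes its hypothesis that the degree be greater than $4n+20$.
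\end{abstract}

\section{Introduction}

Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2n\geq 4$, with symplectic form $\sigma$. By a {\em Lagrangian fibration\/} we mean a surjective morphism $X\rightarrow\PP^n$ whose fibres are connected and Lagrangian for $\sigma$. The basic examples are the Beauville-Mukai integrable systems~\cite{beauville99,mukai84}, in which $X$ is the compactified relative Jacobian of a complete linear system of curves on a K3 surface.

Sawon~\cite{sawonI} conjectured that there are no other Lagrangian fibrations by Jacobians. His setting is a flat family $Y\rightarrow\PP^n$ of integral Gorenstein curves for which $X=\overline{J}^d(Y/\PP^n)$ is a Lagrangian fibration. Writing $\Delta\subset\PP^n$ for the discriminant locus, he proved that
\begin{enumerate}
\item $\deg\Delta\geq 4n+2$,
\item the conjecture holds whenever $\deg\Delta>4n+20$.
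\end{enumerate}
The case $n=2$ of the conjecture is due to Markushevich~\cite{markushevich96}, and several cases with $n\leq 5$ are treated in~\cite{sawonII}. We show (Theorem~\ref{main}) that in this setting $X$ is always a Beauville-Mukai system and $\deg\Delta=6n+18$. Both statements above follow.

Following Hurtubise~\cite{hurtubise96} and Sawon, we obtain the K3 surface as the space of leaves of the null foliation of a two-form on $Y$. The two difficulties are to show that the form has rank two and that the leaves are compact. In~\cite{sawonI} both are overcome by finding rational curves in $Y$, which requires the bound on $\deg\Delta$. We replace the rational curves by two cohomology computations on $\PP^n$. The rank is two because $Y$ has no holomorphic four-forms. The leaves project to hyperplanes in $\PP^n$ because their second fundamental forms make up a section of a bundle which has no non-zero sections.

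As a result we do not need the reduction to $d=1$, Matsushita's theorem on direct images~\cite{matsushita05}, the Hwang-Oguiso classification of singular fibres~\cite{ho09}, the Bogomolov-Miyaoka-Yau inequality, the algebraicity criterion of Kebekus, Sol\'a Conde, and Toma~\cite{ksct07}, or stability theorems for foliations. All of these are used in~\cite{sawonI}, which is the only earlier proof for general $n$ known to us.

Besides the foliation, we owe the following to earlier work. Lemma~\ref{smooth} and its proof are Sawon's, as are the statements of Lemmas~\ref{hodge} and~\ref{leaves} (the latter under his degree hypothesis). Our map to the dual projective space is the `associated hyperplane' of~\cite{sawonI}; it was used in low genus in~\cite{markushevich96,sawonII}, where its image is found from explicit equations of the curves. A related construction of K3 surfaces, which we do not use, appears in recent work of Fu, Wang, and Zheng~\cite{fwz26} on the second Betti number.

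\section{Preliminaries}

We work over $\C$. Throughout, $n\geq 2$ and $B=\PP^n$ is the space of lines in a vector space $V$. The dual space $B^{\vee}$ parametrizes hyperplanes in $B$.

\subsection{Compactified Jacobians}

Let $\pi:Y\rightarrow B$ be a flat projective family of integral Gorenstein curves $Y_t$ of arithmetic genus $g$. Write $\omega$ for the relative dualizing line bundle and $Y^{\circ}\subset Y$ for the open set where $\pi$ is smooth. The compactified relative Jacobian $X=\overline{J}^d(Y/B)$ parametrizes torsion-free sheaves of rank one and degree $d$ on the curves. We use three standard facts.

\begin{enumerate}
\item[(a)] The line bundles form an open subset $J\subset X$. It is a torsor under the smooth group scheme $\mathrm{Pic}^0(Y/B)$, whose Lie algebra is the rank $g$ vector bundle $R^1\pi_*\OO_Y$ (see Sections~8.4 and~9.3 of~\cite{blr90}). Thus $p:J\rightarrow B$ is smooth and surjective, and $T_{J/B}\cong p^*R^1\pi_*\OO_Y$.
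\item[(b)] For $m\geq 2g-1$ the Abel map $\mathrm{Hilb}^m(Y/B)\rightarrow\overline{J}^{-m}(Y/B)$, which takes a subscheme to its ideal sheaf, is smooth (D'Souza and Rego; see Theorem~8.6 of~\cite{ak80}).
\item[(c)] The sheaf $\pi_*\omega$ is dual to $R^1\pi_*\OO_Y$ and commutes with base change. If $g\geq 1$ then each $\omega_{Y_t}$ is globally generated (see Theorem~1.6 of~\cite{hartshorne86}), so the evaluation map $\pi^*\pi_*\omega\rightarrow\omega$ is surjective.
\end{enumerate}

\subsection{Lagrangian fibrations}

Assume from now on that $X\rightarrow B$ is a Lagrangian fibration. Since $\dim X=2n$, fact (a) gives $g=n$.

The {\em discriminant locus\/} $\Delta\subset B$ is the set of $t$ for which $Y_t$ is singular, with its reduced structure. It is also the set of $t$ for which $X_t$ is singular. Indeed, a smooth curve has a smooth Jacobian. Conversely, a smooth fibre $X_t$ is an abelian variety by Liouville's theorem, whereas the Jacobian of a singular integral curve contains an algebraic subgroup $\C$ or $\C^*$.

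\begin{lem}
\label{smooth}
The variety $Y$ is smooth, and $Y\setminus Y^{\circ}$ has codimension at least two.
\end{lem}

\begin{prf}
We recall the argument from~\cite{sawonI}. Twisting by multiples of a local analytic section of $Y^{\circ}\rightarrow B$ identifies the compactified Jacobians of all degrees, locally over $B$. They are therefore all smooth, and by (b) so is $\mathrm{Hilb}^m(Y/B)$ for $m=2n-1$. Given $y\in Y_t$, add $m-1$ other distinct smooth points of $Y_t$. The germ of the Hilbert scheme at the resulting subscheme is the fibre product over $B$ of the germs of $Y$ at these $m$ points, namely $(Y,y)\times(\C^{m-1},0)$. Hence $Y$ is smooth at $y$.

By generic smoothness $\Delta\neq B$. As $Y\setminus Y^{\circ}$ is finite over $\Delta$, it has dimension at most $n-1$, while $\dim Y=n+1$.
\end{prf}

\begin{lem}
\label{hodge}
We have $R^1\pi_*\OO_Y\cong\Omega^1_B$, and dually $\pi_*\omega\cong TB$.
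\end{lem}

\begin{prf}
The fibres of the submersion $p:J\rightarrow B$ are Lagrangian, so $\sigma$ identifies $T_{J/B}$ with $p^*\Omega^1_B$. By (a),
$$p^*R^1\pi_*\OO_Y\cong p^*\Omega^1_B.$$
The lemma follows from the projection formula once we know that $p_*\OO_J=\OO_B$. Let $U\subset B$ be an analytic open set over which $p$ has a section $s$, and let $h$ be a holomorphic function on $p^{-1}(U)$. The fibres over $U\setminus\Delta$ are compact and connected, so $h=h\circ s\circ p$ on a dense subset of $p^{-1}(U)$, and hence on all of it.
\end{prf}

\subsection{The Beauville-Mukai system}

We call $X$ a {\em Beauville-Mukai integrable system\/} if $Y\rightarrow B$ is the universal curve of a complete linear system on a K3 surface. The degree of its discriminant is known (see Section~5 of~\cite{sawon08}). We include the classical count because we need it for the reduced discriminant, on a K3 surface which may not be generic.

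\begin{lem}
\label{degree}
Let $A$ be an ample and globally generated line bundle on a K3 surface $S$, with $A^2=2n-2$. If every curve in $|A|$ is integral, then the singular curves form a hypersurface $\Delta\subset|A|$ of degree $6n+18$.
\end{lem}

\begin{prf}
If $n=2$ then $|A|$ makes $S$ a double plane branched over a smooth sextic. Then $\Delta$ is the dual curve of the sextic, of degree $6\cdot 5=30$.

Let $n\geq 3$. By Saint-Donat, Theorems~5.2 and~6.1 of~\cite{sd74}, $A$ is very ample unless either $A\cong\OO(2C)$ for a curve $C$, or there is a curve $E$ with $E^2=0$ and $A\cdot E=2$. In the first case $|A|$ has a non-reduced member. In the second case $(A-E)^2\geq 0$ and $A\cdot(A-E)>0$, so $A-E$ is effective and non-zero by Riemann-Roch, and again $|A|$ has a non-integral member.

So $A$ is very ample and $\Delta$ is the dual variety of $S$, which is irreducible. A generic line in $|A|$ is a Lefschetz pencil, i.e., each of its $N$ singular members has just one node (see Section~2.1 of~\cite{voisin03}). The total space of the pencil is $S$ blown up in $2n-2$ points. Computing its Euler characteristic in two ways gives
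$$24+(2n-2)=2(2-2n)+N.$$
Thus a generic line meets $\Delta$ in exactly $N=6n+18$ points.
\end{prf}

\section{Statement of the theorem}

\begin{thm}
\label{main}
Let $n\geq 2$, and suppose that $X=\overline{J}^d(Y/\PP^n)$ is a Lagrangian fibration, where $Y\rightarrow\PP^n$ is a flat family of integral Gorenstein curves. Then
\begin{enumerate}
\item the discriminant locus $\Delta\subset\PP^n$ is a hypersurface of degree $6n+18$,
\item the family $Y\rightarrow\PP^n$ is a complete linear system on a K3 surface, so that $X$ is a Beauville-Mukai integrable system.
\end{enumerate}
\end{thm}

Since $6n+18\geq 4n+2$, we recover the main theorem of~\cite{sawonI}.

\begin{cor}[Sawon]
Under the same hypotheses $\deg\Delta\geq 4n+2$, and $X$ is a Beauville-Mukai integrable system if $\deg\Delta>4n+20$.
\end{cor}

\begin{rmk}
The manifold $X$ enters the proof only through Lemmas~\ref{smooth} and~\ref{hodge}. The conclusions therefore hold for any flat projective family of integral curves over $\PP^n$ with $Y$ smooth and $R^1\pi_*\OO_Y\cong\Omega^1_{\PP^n}$.
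\end{rmk}

\section{The proof of Theorem~\ref{main}}

\subsection{Outline}

Fix an isomorphism $\pi_*\omega\cong TB$. By (c), evaluation gives an exact sequence of vector bundles on $Y$,
\begin{equation}
\label{F}
0\longrightarrow F\longrightarrow\pi^*TB\stackrel{\theta}{\longrightarrow}\omega\longrightarrow 0,
\end{equation}
which defines a bundle $F$ of rank $n-1$. Composing $\theta$ with the surjection in the Euler sequence gives a surjection $V\otimes\pi^*\OO(1)\rightarrow\omega$, and hence a morphism $f:Y\rightarrow B^{\vee}$ with
\begin{equation}
\label{omega}
\omega\cong f^*\OO(1)\otimes\pi^*\OO(1).
\end{equation}
Geometrically, $f(y)$ is the hyperplane through $\pi(y)$ whose tangent space there is $F_y$.

We first lift $F$ to a foliation on $Y$. We then show that $f$ is constant on its leaves. The K3 surface will be the Stein factorization of $f$.

\subsection{The characteristic foliation}

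We have $\pi_*\OO_Y=\OO_B$ and $R^1\pi_*\OO_Y\cong\Omega^1_B$. The only non-zero terms in the Leray spectral sequence of $\OO_Y$ are therefore $\HH^0(B,\OO_B)\cong\C$ and $\HH^1(B,\Omega^1_B)\cong\C$. By Hodge symmetry on the projective manifold $Y$,
\begin{equation}
\label{forms}
h^{k,0}(Y)=h^{0,k}(Y)=\left\{\begin{array}{cl} 1 & k=0,2, \\ 0 & \mbox{otherwise.}\end{array}\right.
\end{equation}

\begin{lem}
\label{foliation}
There is an involutive subbundle of $TY$ which $d\pi$ maps isomorphically onto $F$.
\end{lem}

\begin{prf}
By~(\ref{forms}) there is a non-zero holomorphic two-form $\tau$ on $Y$, and $\tau\wedge\tau=0$. It is closed because $Y$ is projective. On $Y^{\circ}$ we have the exact sequence
$$0\rightarrow\pi^*\Omega^2_B\rightarrow\Omega^2_Y\rightarrow\pi^*\Omega^1_B\otimes\omega\rightarrow 0.$$
By Lemma~\ref{smooth} and Hartogs' theorem, sections over $Y^{\circ}$ of a vector bundle on $Y$ extend to $Y$. The spaces of sections of the outer terms are thus $\HH^0(B,\Omega^2_B)=0$ and $\HH^0(B,\Omega^1_B\otimes TB)=\C\cdot\mathrm{id}$, where the identity corresponds to $\theta$. So after rescaling, $\tau$ maps to $\theta$. This means that for $y\in Y^{\circ}$, $v\in T_yY$, and $w$ spanning $\ker d\pi_y$,
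$$\tau(v,w)=\theta(d\pi(v))(w).$$

Since $\theta\circ d\pi_y$ is surjective, $w\notin\ker\tau_y$. In particular $\tau_y\neq 0$, and then $\tau\wedge\tau=0$ implies that $\tau_y$ has rank two, so $\ker\tau_y$ has dimension $n-1$. The formula also shows that $d\pi(\ker\tau_y)\subset F_y$. Hence $d\pi:\ker\tau\rightarrow F$ is an isomorphism over $Y^{\circ}$.

By Hartogs' theorem its inverse extends to a map $j:F\rightarrow TY$ on all of $Y$. By continuity $d\pi\circ j$ is the inclusion $F\subset\pi^*TB$, so $j$ is injective on every fibre and $j(F)$ is a subbundle. It is involutive over $Y^{\circ}$, being the kernel of a closed form, and so it is involutive everywhere.
\end{prf}

From now on we also regard $F$ as a subbundle of $TY$.

\subsection{Linearity of the leaves}

The projection $\pi$ immerses each leaf of $F$ as a hypersurface in $B$, with normal bundle $\omega$. The next lemma, which is the key step, will force the projective second fundamental form (see~\cite{gh79}) of these hypersurfaces to vanish.

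\begin{lem}
\label{vanishing}
We have $\HH^0(Y,\Sym^2F^{\vee}\otimes\omega)=0$.
\end{lem}

\begin{prf}
A quadratic form vanishes on a hyperplane exactly when it is divisible by the equation of the hyperplane. So~(\ref{F}) gives an exact sequence
$$0\longrightarrow\pi^*\Omega^1_B\stackrel{\cdot\theta}{\longrightarrow}\pi^*\Sym^2\Omega^1_B\otimes\omega\longrightarrow\Sym^2F^{\vee}\otimes\omega\longrightarrow 0.$$
Pushing forward and using Lemma~\ref{hodge}, we obtain the exact sequence
$$0\longrightarrow\Omega^1_B\stackrel{\mu}{\longrightarrow}\Sym^2\Omega^1_B\otimes TB\longrightarrow\pi_*(\Sym^2F^{\vee}\otimes\omega)\longrightarrow\Omega^1_B\otimes\Omega^1_B.$$
In local coordinates $\mu(\alpha)=\sum_i(\alpha\,dz_i)\otimes\partial/\partial z_i$. The contraction
$$\alpha\beta\otimes v\mapsto\alpha(v)\beta+\beta(v)\alpha$$
takes $\mu(\alpha)$ to $(n+1)\alpha$, so the cokernel of $\mu$ is a direct summand of $\Sym^2\Omega^1_B\otimes TB$.

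It is therefore enough to show that $\Sym^2\Omega^1_B\otimes TB$ and $\Omega^1_B\otimes\Omega^1_B$ have no non-zero sections. Because $\Omega^1_B\subset V^{\vee}\otimes\OO(-1)$, they embed in direct sums of copies of $TB(-2)$ and $\OO(-2)$, respectively. Clearly $\HH^0(B,\OO(-2))=0$, and the Euler sequence gives $\HH^0(B,TB(-2))=0$ since $n\geq 2$.
\end{prf}

\begin{lem}
\label{constant}
The morphism $f$ is constant on each leaf of $F$.
\end{lem}

\begin{prf}
Locally on $Y$, lift $\pi$ and $f$ to nowhere zero holomorphic maps $\xi$ and $\lambda$ with values in $V$ and $V^{\vee}$. These are local frames of $\pi^*\OO(-1)$ and $f^*\OO(-1)$. Let $u$ and $v$ denote local sections of $F\subset TY$, acting on $\xi$ and $\lambda$ by differentiation. By the definition of $f$, at each point the kernel of $\lambda$ is spanned by $\xi$ and the vectors $v\xi$. Differentiating $\langle\lambda,\xi\rangle=0$ and $\langle\lambda,v\xi\rangle=0$ along $u$ gives
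$$\langle u\lambda,\xi\rangle=0\qquad\mbox{and}\qquad\II(u,v):=\langle\lambda,uv\xi\rangle=-\langle u\lambda,v\xi\rangle.$$
The first expression for $\II$ is symmetric in $u$ and $v$, because $[u,v]$ lies in $F$. The second shows that $\II$ is $\OO_Y$-bilinear, and that it is multiplied by $ab$ when $\lambda$ and $\xi$ are multiplied by functions $a$ and $b$. In view of~(\ref{omega}), $\II$ defines a global section of $\Sym^2F^{\vee}\otimes\omega$.

By Lemma~\ref{vanishing}, $\II=0$. So $u\lambda$ annihilates $\xi$ and all the $v\xi$, and is therefore a multiple of $\lambda$. This says that $df(u)=0$.
\end{prf}

\subsection{The space of leaves}

\begin{lem}
\label{leaves}
Let $H\in B^{\vee}$, and let $L$ be a connected component of $f^{-1}(H)$ with its reduced structure. Then $L$ is a leaf of $F$, and $\pi$ maps it isomorphically onto the hyperplane $H\subset B$.
\end{lem}

\begin{prf}
We have $\pi(L)\subset H$ by the definition of $f$. By~(\ref{omega}), $f^*\OO(1)$ has degree $2n-2>0$ on each integral curve $Y_t$, so $L\cap Y_t$ is finite. Hence $\dim L\leq n-1$.

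Take a foliation chart $U\times W\subset\C^{n-1}\times\C^2$ around a point of $L$. By Lemma~\ref{constant}, $L$ meets this chart in $U\times W_0$ for some analytic subset $W_0\subset W$, and $W_0$ is discrete by the dimension bound. So $L$ is a compact leaf. Since $d\pi$ is injective on $F$, the map $L\rightarrow H$ is a local isomorphism of compact connected manifolds, and thus a covering. It is an isomorphism because $H\cong\PP^{n-1}$ is simply connected.
\end{prf}

It remains to deduce Theorem~\ref{main}.

\begin{prf}
Let
$$Y\stackrel{q}{\longrightarrow}S\stackrel{\phi}{\longrightarrow}B^{\vee}$$
be the Stein factorization of $f$. Then $S$ is normal and projective, and it is a surface by Lemma~\ref{leaves}. As $\phi$ is finite, $A=\phi^*\OO(1)$ is ample and globally generated. The incidence divisor
$$I=\{(s,t)\in S\times B\;|\;t\in\phi(s)\}$$
belongs to the linear system $|A\boxtimes\OO(1)|$. It is a $\PP^{n-1}$-bundle over $S$, and so it is normal. By Lemma~\ref{leaves} the morphism $(q,\pi):Y\rightarrow I$ is bijective, and by Zariski's Main Theorem it is an isomorphism.

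Thus $Y$ is a projective bundle over $S$. It follows that $S$ is smooth, and that $\HH^1(S,\OO_S)=\HH^1(Y,\OO_Y)=0$ by~(\ref{forms}). Adjunction for $I\subset S\times B$ gives
$$\omega\cong q^*(K_S\otimes A)\otimes\pi^*\OO(1).$$
Comparing with~(\ref{omega}), we find that $q^*K_S$ is trivial, and hence so is $K_S=q_*q^*K_S$. Therefore $S$ is a K3 surface.

For $t=[\xi]\in B$, the isomorphism $Y\cong I$ identifies $Y_t$ with the zero scheme of the image of $\xi$ under
$$\phi^*:V=\HH^0(B^{\vee},\OO(1))\longrightarrow\HH^0(S,A).$$
This linear map is injective because every $Y_t$ is a curve. The curves have genus $n$, so $A^2=2n-2$, and $h^0(S,A)=n+1$ by Riemann-Roch and Kodaira vanishing. So $\phi^*$ is an isomorphism and $Y\rightarrow B$ is the universal curve over $|A|$. This proves the second statement of the theorem, and the first now follows from Lemma~\ref{degree}.
\end{prf}

\end{document}
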